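# On the cost of balancing arithmetic formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that arithmetic formulas cannot be balanced at linear or quasi-linear cost. Over every field there are read-once formulas of size at most $n$ such that every equivalent formula, even with subtraction and division, satisfies size × depth $\ge n\cdot 2^{\Omega(\sqrt{\log n})}$. This is optimal up to the constant in the exponent. For depth bounds $2^{\omega(\sqrt{\log n})}\le D\le n^{o(1)}$, the size needed in the worst case is $n^{1+(1\pm o(1))/\log D}$, so the balancing method of Bshouty, Cleve and Eberly is optimal in this range. Our technique also shows that the product of $n$ matrices of format $4\times4$ requires division-free formulas of size $n\cdot2^{\Omega(\sqrt{\log n})}$, regardless of depth.

## 1 Introduction

**Balancing formulas.** An arithmetic formula is a binary tree that combines variables and field constants by arithmetic operations. Its *size* is the number of variable occurrences, and its *depth* measures the time for a parallel evaluation. The depth can be linear in the size, as in the Horner scheme
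$$a_0+b_1\bigl(a_1+b_2(a_2+\cdots+b_{m-1}(a_{m-1}+b_ma_m)\cdots)\bigr).\tag{1}$$
To reduce the depth of (1), one cuts it in the middle and computes the two coefficients of the affine function defined by the outer half. The price is that the variables $b_i$ of this half are read twice.

Brent, Kuck and Maruyama [4] and Brent [3] showed that every formula of size $n$ has an equivalent formula of depth $O(\log n)$ and polynomial size. Bshouty, Cleve and Eberly [5] lowered the size to $O(n^{1+\varepsilon})$ for every $\varepsilon>0$, at depth $2^{O(1/\varepsilon)}\log n$. Bonet and Buss [2] gave a simpler proof, and Fournier et al. [10] replaced the factor $\log n$ by the logarithm of the degree for homogeneous formulas of unbounded fan-in.

These results leave open whether a substantial increase in size is needed at all. Can every formula be balanced within size $O(n)$, or at least $n\log^{O(1)}n$? We are not aware of any superlinear lower bound for this problem when the new formula may use cancellations.

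**Contributions.** We answer the question in the negative, over every field. Theorem 3.1 says, roughly, that reducing the depth to $n^{1/k}$ costs a factor $2^k$ in size, for all $k$ up to a constant multiple of $\sqrt{\log n}$. The hard formulas are nested Horner schemes in which every variable occurs once. This has the following consequences.

- Linear size forces polynomial depth. For every constant $c$ there is an $\varepsilon>0$ such that size $cn$ and depth $n^\varepsilon$ cannot be achieved together.
- The best achievable product of size and depth is $n\cdot2^{\Theta(\sqrt{\log n})}$ in the worst case. In particular, polylogarithmic depth requires size $n\cdot2^{\Omega(\sqrt{\log n})}$.
- For $2^{\omega(\sqrt{\log n})}\le D\le n^{o(1)}$, the worst-case size at depth $D$ is $n^{1+(1\pm o(1))/\log D}$.

Only the lower bounds are new. The upper bounds follow from the method of [5, 2]. At depth $O(\log n)$ a gap remains between our bound and $n^{1+\varepsilon}$.

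The proof starts from the chain rule, which writes $\partial F/\partial x$ as a sum with one product for each occurrence of $x$. We group the factors of each product by the size of the subformula they come from. For every group we construct derivations that treat the other groups as constants. Small subformulas are avoided by giving the derivations a sparse random support. Large subformulas are rare in a shallow formula, so they can be made constant by solving a small linear system. Each occurrence of $x$ then contributes rank at most one to a matrix of derivatives. For a nested Horner scheme with $k$ levels, this matrix has rank at least $2^k$.

In Section 4 we apply the same argument to products of matrices of constant size, which are complete for formulas under polynomial-size projections [1]. Here the rank grows faster than the cost of balancing, and we obtain the lower bound $n\cdot2^{\Omega(\sqrt{\log n})}$ without any depth restriction. We know of no earlier bound beyond $n\log^{O(1)}n$ for general formulas computing such products.

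**Broader context: lower bounds and cancellations.** The closest earlier results concern the Boolean analogue of (1). Commentz-Walter [7] proved that monotone formulas for it satisfy size × depth $=\Omega(n\log^2n)$. Commentz-Walter and Sattler [8] obtained a weaker tradeoff in the presence of negations. In the monotone arithmetic setting, Shamir and Snir [15] and Coppersmith and Schieber [9] found formulas of size $n$ that need depth about $1.16\log n$ and $1.5\log n$, respectively. None of these results covers arithmetic cancellations.

For unbounded fan-in there are superpolynomial lower bounds at very small depth [12], and for multilinear formulas at depth $o(\log n)$ [6]. They do not reach depth $O(\log n)$. Kalorkoti's method [11] handles general formulas, but it ignores depth and so gives only linear bounds for read-once polynomials.

Our proof builds on two familiar ideas. The use of the rank of a matrix of coefficients or derivatives goes back to Nisan [13] and to Nisan and Wigderson [14]. Shpilka and Wigderson [16] removed the few large gates of a depth-three formula by passing to a subspace of small codimension. We impose such constraints on derivations, and we do so on many scales at once, so that the gains multiply.

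## 2 Preliminaries

Throughout, $K$ is an arbitrary field and $K(X)$ is the field of rational functions in a finite set $X$ of variables. Logarithms are to base 2.

### 2.1 Formulas

A *formula* is a rooted tree whose leaves are labelled with elements of $X\cup K$. Every inner node has two ordered children and is labelled with $+$, $-$, $\times$ or $\div$. A node $v$ has a value $\mathrm{val}(v)\in K(X)$, and division by the zero function is not allowed. Two formulas are *equivalent* if their roots have the same value. A formula is *division-free* if it does not use $\div$, and *read-once* if no variable occurs twice.

The *size* $|v|$ of a node is the number of leaves in its subformula that carry a variable. The size of a formula is the size of its root. Its *depth* is the maximal number of edges on a path from the root to a leaf. Counting constant leaves as well would change our results only by constant factors, since a chain of division-free operations with constant operands computes an affine function.

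Let $u$ be a node with parent $v$. The *weight* $\omega(u)\in K(X)$ is the partial derivative of the operation at $v$ with respect to the argument supplied by $u$, evaluated at the values of the children of $v$. For example, if $v$ is a product, then $\omega(u)$ is the value of the sibling of $u$. In all cases, $\omega(u)$ involves only variables that occur below $v$. If the formula computes $F$, the chain rule gives
$$\frac{\partial F}{\partial x}=\sum_{\ell}\ \prod_{u\in \mathrm{path}(\ell)}\omega(u).\tag{2}$$
Here $\ell$ ranges over the leaves labelled $x$, and $\mathrm{path}(\ell)$ consists of the non-root nodes on the path from $\ell$ to the root.

Depth enters our lower bounds only through the following observation.

**Lemma 2.1.** *Let $s>0$. In a formula of size $L$ and depth at most $D$, at most $2DL/s$ nodes have a parent of size greater than $s$.*

*Proof.* Inner nodes have distance $0,\dots,D-1$ from the root. Nodes at the same distance have disjoint subformulas, so at most $L/s$ of them have size greater than $s$. ∎

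### 2.2 Derivations

A *derivation* is a $K$-linear map $\delta\colon K(X)\to K(X)$ with $\delta(fg)=\delta(f)g+f\delta(g)$. It is determined by its values on $X$, which can be chosen freely. Its *support* is $\{y\in X:\delta(y)\ne0\}$. A linear combination of derivations with coefficients from $K(X)$ is again a derivation.

We say that $\delta$ *annihilates* $f$ if $\delta(f)=0$. In this case $\delta(fg)=f\delta(g)$ for all $g$. The annihilated elements form a subfield, which contains $K$ and all variables outside the support.

**Lemma 2.2.** *Let $\theta_1,\dots,\theta_p$ be derivations and let $G\subseteq K(X)$ be finite. There are $\alpha_1,\dots,\alpha_p\in K(X)$, all but at most $|G|$ of them equal to $1$, such that $\sum_i\alpha_i\theta_i$ annihilates every element of $G$.*

*Proof.* The conditions $\sum_i\alpha_i\theta_i(f)=0$ for $f\in G$ form a homogeneous linear system over $K(X)$. Its echelon form has at most $|G|$ pivot unknowns. Set all other unknowns to $1$ and solve for the pivots. ∎

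### 2.3 Balancing

The next lemma is a version of the construction in [5, 2]. We include a proof because we need the exact factor $2^j$.

**Lemma 2.3.** *Let $q\ge1$ and $j\ge0$ be integers. A division-free formula of size $L\le q^j$ has an equivalent division-free formula of size at most $2^jL$ and depth at most $d_j=3j(q-1)+2$.*

*Proof.* We use induction on $j$. For $j=0$, the formula computes a constant or an affine function of one variable, and the statement is clear.

Let $j\ge1$ and $s=q^{j-1}$. By a second induction on $i=1,\dots,q$, we show that the value of every node $v$ with $|v|\le is$ has a division-free formula of size at most $2^j|v|$ and depth at most $d_{j-1}+3(i-1)$. The case $i=q$ is the lemma, and the case $i=1$ follows from the outer induction.

Let $i\ge2$. We may assume $|v|>(i-1)s$. Take a lowest node $u$ in the subformula of $v$ with $|u|>(i-1)s$. It is an inner node, its children $u_1,u_2$ have size at most $(i-1)s$, and $|v|-|u|<s$. If $\circ$ is the operation at $u$, then
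$$\mathrm{val}(v)=a\cdot\bigl(\mathrm{val}(u_1)\circ\mathrm{val}(u_2)\bigr)+b .$$
Here $b$ is computed by the subformula of $v$ with $u$ replaced by $0$. Up to sign, $a$ is the product of the operands that are multiplied onto the path from $u$ to $v$. So $a$ and $b$ have formulas of size at most $|v|-|u|$.

Apply the outer induction to $a$ and $b$, and the inner induction to $u_1$ and $u_2$. The resulting formula has size at most $2\cdot2^{j-1}(|v|-|u|)+2^j|u|=2^j|v|$ and depth at most $3+d_{j-1}+3(i-2)$. ∎

## 3 The tradeoff between size and depth

The goal of this section is the following theorem.

**Theorem 3.1.** *Let $n,k\ge1$ be integers.*

1. *Every division-free formula of size at most $n$ has an equivalent division-free formula of size at most $2^kn$ and depth at most $3k\lceil n^{1/k}\rceil$.*
2. *Suppose that $n^{1/k}\ge2^{4k+12}$. There is a read-once formula over $+$ and $\times$ of size at most $n$, whose value depends on at least $n/(8k)$ variables, such that every equivalent formula of depth at most $n^{1/k}/2^{4k+12}$ has size at least $2^kn/(16k)$.*

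Before the proof, we sketch why a shallow formula for (1) must read most $b_i$ twice. The sketch is not used later. Suppose that $a_0$ and $a_m$ are replaced by long sums of variables. The derivative with respect to $b_i$ is $f=b_1\cdots b_{i-1}U_i$, where $U_i=a_i+b_{i+1}(\cdots)$.

Let $Q$ differentiate with respect to a random summand of $a_m$, and let $P$ be a derivation that changes the $a_j$ so that $P(U_i)=1$. Then
$$\begin{pmatrix}f&Qf\\ Pf&PQf\end{pmatrix}=b_1\cdots b_{i-1}\begin{pmatrix}U_i&b_{i+1}\cdots b_m\\1&0\end{pmatrix}$$
has rank two. If $b_i$ occurs only once, then (2) gives $f=f_1f_2$, where $f_1$ comes from small subformulas and $f_2$ from large ones. The factor $f_1$ involves few variables, so $Q$ is likely to annihilate it. There are few large subformulas, so $P$ can be chosen to annihilate $f_2$ and $Qf_2$ while keeping $P(U_i)=1$ for most $i$. But then the matrix has rank one.

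We now set up this argument for many scales.

### 3.1 Probes

Fix a non-empty set $Z\subseteq X$ of *marked variables* and an integer $m\ge2$.

A *probe of scale* $\sigma\ge1$ is a partition of $Z$ into classes of size at most $m^{\sigma-1}$, together with a derivation $\theta_C$ for every class $C$. Its support is the union of the supports of the $\theta_C$. A *combination* of the probe is a derivation $\sum_C\alpha_C\theta_C$ with specified coefficients $\alpha_C\in K(X)$. It is *normalized at* $x\in Z$ if $\alpha_C=1$ for the class $C$ containing $x$.

A random probe of scale $\sigma$ is *thin* if every variable lies in its support with probability at most $m^{1-\sigma}$. A *$(g,h)$-system* consists of at most $g$ thin random probes of each scale $\sigma=1,\dots,h$. They are defined on a common finite probability space and need not be independent. A *choice* for the system is an outcome together with one combination of each probe. It is normalized at $x$ if all these combinations are.

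Given a choice, let $W_\sigma$ be the set of words of length at most two whose letters are the chosen combinations of scale $\sigma$. Thus $|W_\sigma|\le3g^2$. Words act on $K(X)$ by composition, and the empty word acts as the identity.

For $f\in K(X)$ we define a matrix $\mathrm{Mat}(f)$ over $K(X)$. Its rows are indexed by the tuples $(w_\sigma)_{\sigma\text{ odd}}$ and its columns by the tuples $(w_\sigma)_{\sigma\text{ even}}$, where $w_\sigma\in W_\sigma$. The corresponding entry is
$$w_1w_2\cdots w_h(f).$$
The derivations need not commute. It matters that $w_h$ is applied first and $w_1$ last.

**Lemma 3.2.** *Let $F\in K(X)$ and $R,D\ge1$, and consider a $(g,h)$-system with*
$$m\ge48\,g^4h^2R^2D.$$
*Suppose that $\mathrm{Mat}(\partial F/\partial x)$ has rank at least $R$ for every $x\in Z$ and every choice normalized at $x$. Then every formula of depth at most $D$ for $F$ has size at least $R|Z|/2$.*

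*Proof.* Assume that $F$ has a formula of depth at most $D$ and size $L<R|Z|/2$. Call a marked variable *rare* if it occurs fewer than $R$ times. More than $|Z|/2$ variables are rare. Put
$$s_\sigma=\frac{m^\sigma}{4ghR}\quad(0\le\sigma<h),\qquad s_h=\infty .$$
A node with parent $v$ has *scale* $\sigma$ if $s_{\sigma-1}<|v|\le s_\sigma$. Since $s_0<1$, every node that appears in (2) has a scale.

*Step 1: avoiding small subformulas.* For rare $x$ and $0\le\sigma<h$, let $N_\sigma(x)$ be the set of variables that occur in some subformula of size at most $s_\sigma$ containing $x$. Each occurrence of $x$ lies in at most one maximal such subformula, so $|N_\sigma(x)|\le Rs_\sigma$.

Call a rare variable $x$ *exposed* if, for some $\sigma$, the support of a probe of scale $\sigma$ meets $N_{\sigma-1}(x)$. By thinness, a single probe exposes $x$ with probability at most
$$Rs_{\sigma-1}m^{1-\sigma}=\frac1{4gh}.$$
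There are at most $gh$ probes, so the expected number of exposed variables is at most $|Z|/4$. Fix an outcome with at most $|Z|/4$ exposed variables.

*Step 2: making large subformulas constant.* We select the combinations in the order $\sigma=h,h-1,\dots,1$. When scale $\sigma$ is reached, the sets $W_\tau$ with $\tau>\sigma$ are already defined. Let
$$G_\sigma=\{\,w(\omega(u)) : u\text{ has scale }\tau>\sigma\text{ and }w\in W_\tau\,\}.$$
Then $G_h=\emptyset$. For $\sigma<h$, Lemma 2.1 and the assumption on $m$ give
$$|G_\sigma|\le3g^2\cdot\frac{2DL}{s_\sigma}\le\frac{12g^3hR^2D\,|Z|}{m^\sigma}\le\frac{|Z|}{4gh\,m^{\sigma-1}}.$$

For each probe of scale $\sigma$, use Lemma 2.2 to select a combination that annihilates $G_\sigma$ and has at most $|G_\sigma|$ coefficients different from $1$. The classes have size at most $m^{\sigma-1}$, so this combination is normalized at all but at most $|Z|/(4gh)$ marked variables. Hence the whole choice is normalized at all but at most $|Z|/4$ marked variables.

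By Steps 1 and 2, there is a rare variable $x$ that is not exposed and at which the choice is normalized.

*Step 3: each occurrence of $x$ contributes rank at most one.* Take a leaf $\ell$ labelled $x$. Write its summand in (2) as $f_1f_2\cdots f_h$, where $f_\tau$ is the product of the weights of the nodes of scale $\tau$ in $\mathrm{path}(\ell)$. Every chosen combination $\delta$ of scale $\sigma$ has two properties.

- If $\tau<\sigma$, then $\delta(f_\tau)=0$. Indeed, $f_\tau$ involves only variables from $N_{\sigma-1}(x)$, and these lie outside the support of $\delta$.
- If $\tau>\sigma$ and $w\in W_\tau$, then $\delta(w(f_\tau))=0$. Indeed, $W_\tau$ is closed under deleting letters, so the product rule writes $w(f_\tau)$ as a sum of products of elements of $G_\sigma$.

Hence every letter of $w_\sigma$ annihilates all factors of
$$f_1\cdots f_{\sigma-1}\cdot f_\sigma\cdot w_{\sigma+1}(f_{\sigma+1})\cdots w_h(f_h)$$
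except possibly $f_\sigma$. Downward induction on $\sigma$ yields
$$w_1\cdots w_h(f_1\cdots f_h)=\prod_{\sigma\text{ odd}}w_\sigma(f_\sigma)\cdot\prod_{\sigma\text{ even}}w_\sigma(f_\sigma).$$
Therefore $\mathrm{Mat}(f_1\cdots f_h)$ has rank at most one.

The map $\mathrm{Mat}$ is additive and $x$ is rare. By (2), the rank of $\mathrm{Mat}(\partial F/\partial x)$ is less than $R$, a contradiction. ∎

### 3.2 Nested Horner schemes

For $m\ge2$ we define read-once formulas $H_0,H_1,\dots$. The formula $H_0$ is a single marked variable. For $t\ge1$, let
$$H_t=A_0+B_1\bigl(A_1+B_2(A_2+\cdots+B_{m-1}(A_{m-1}+B_mA_m)\cdots)\bigr),\tag{3}$$
where all parts have disjoint sets of variables and

- $B_1,\dots,B_m$ are copies of $H_{t-1}$,
- $A_0$ and $A_m$ are sums of $m^t$ unmarked variables each,
- $A_1,\dots,A_{m-1}$ are sums of $m^{t-1}$ unmarked variables each.

The formula $H_t$ has $m^t$ marked variables. Its size satisfies $|H_t|\le m|H_{t-1}|+3m^t$, and hence $|H_t|\le(3t+1)m^t$.

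**Lemma 3.3.** *Let $k,D\ge1$ and $m\ge768\,(k+1)^2\,4^kD$. Every formula of depth at most $D$ that is equivalent to $H_k$ has size at least $2^{k-1}m^k$.*

*Proof.* We apply Lemma 3.2 with $g=2$, $h=k+1$ and $R=2^k$. We identify subformulas of $H_k$ with their values and call the copies of $H_t$ in $H_k$ the *blocks of level $t$*.

*The probes.* Consider a block $B$ of level $t\ge1$, written as in (3). Put $U_m=A_m$ and $U_j=A_j+B_{j+1}U_{j+1}$ for $0\le j<m$, so that $U_0=B$. Pick a uniformly random variable from each sum $A_j$, and let $\partial_j$ be the partial derivative with respect to it. We attach to $B$ the derivations
$$\pi_{B,i}=\partial_i-B_i\,\partial_{i-1}\quad(1\le i\le m),\qquad \kappa_B=\partial_m-B_1\cdots B_m\,\partial_0 .$$
We have $\partial_iU_j=B_{j+1}\cdots B_i$ for $j\le i$, where the empty product is $1$, and $\partial_iU_j=0$ for $j>i$. It follows that
$$\pi_{B,i}(U_j)=\begin{cases}1&\text{if }j=i,\\0&\text{if }j\neq i,\end{cases}\qquad
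\kappa_B(U_j)=\begin{cases}B_{j+1}\cdots B_m&\text{if }j\ge1,\\0&\text{if }j=0.\end{cases}\tag{4}$$

These derivations annihilate every block of $H_k$. For blocks that do not contain $B$, this holds because the supports lie in the sums $A_j$ of $B$. For $B=U_0$ it follows from (4). A block containing $B$ is a polynomial in $B$ and in variables outside $B$, so it is annihilated as well.

For each $1\le t\le k$ we define two probes.

- The first has scale $t$. For every block $B$ of level $t$ and every $1\le i\le m$, the $m^{t-1}$ marked variables of $B_i$ form a class with derivation $\pi_{B,i}$.
- The second has scale $t+1$. For every block $B$ of level $t$, the $m^t$ marked variables of $B$ form a class with derivation $\kappa_B$.

The first probe is thin because every $A_j$ has at least $m^{t-1}$ variables. The second is thin because $A_0$ and $A_m$ have $m^t$ variables. So we have a $(2,k+1)$-system.

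*The rank.* Let $x$ be marked and take a choice normalized at $x$. Denote the combinations of the first and second probe for level $t$ by $P_t$ and $Q_t$.

For $1\le t\le k$, consider the block $B$ of level $t$ that contains $x$, and let $B_i$ be its sub-block containing $x$. In this block, put $Y_t=U_i$ and $c_t=B_{i+1}\cdots B_m$. Since $\partial B/\partial x=B_1\cdots B_{i-1}\,U_i\cdot\partial B_i/\partial x$, we get
$$\frac{\partial H_k}{\partial x}=c\,Y_1Y_2\cdots Y_k,\tag{5}$$
where $c$ is a product of blocks. The elements $c,c_1,\dots,c_k$ are non-zero, and all $P_t$ and $Q_t$ annihilate them.

The element $Y_t$ is a polynomial in blocks and in the sums $A_j$ of $B$. So it is annihilated by every derivation attached to a block other than $B$. Normalization at $x$ and (4) now give
$$P_t(Y_t)=1,\qquad Q_t(Y_t)=c_t,\qquad P_r(Y_t)=Q_r(Y_t)=0\quad(r\ne t).$$

For $d,e\in\{0,1\}^k$, consider the words
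$$w_1=P_1^{d_1},\qquad w_\sigma=Q_{\sigma-1}^{e_{\sigma-1}}P_\sigma^{d_\sigma}\quad(2\le\sigma\le k),\qquad w_{k+1}=Q_k^{e_k}.$$
The product rule applied to (5) shows that
$$w_1\cdots w_{k+1}\Bigl(\frac{\partial H_k}{\partial x}\Bigr)=c\prod_{t=1}^k\Gamma_t[d_t,e_t],\qquad\text{where }\ \Gamma_t=\begin{pmatrix}Y_t&c_t\\1&0\end{pmatrix}$$
has rows and columns indexed by $0,1$.

The scales of $P_t$ and $Q_t$ have different parity. So one of $d_t,e_t$ belongs to the row index of $\mathrm{Mat}(\partial H_k/\partial x)$ and the other to the column index. We have therefore found a submatrix that equals $c$ times a Kronecker product of $k$ matrices, the $t$-th being $\Gamma_t$ or its transpose. Since $\det\Gamma_t=-c_t\ne0$, this submatrix has rank $2^k$. Lemma 3.2 gives the claimed bound. ∎

### 3.3 Proof of the tradeoff

*Proof of Theorem 3.1.* Part 1 is Lemma 2.3 with $j=k$ and $q=\lceil n^{1/k}\rceil$.

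For part 2, let
$$D=\bigl\lfloor n^{1/k}/2^{4k+12}\bigr\rfloor\ge1,\qquad m=\bigl\lfloor (n/(3k+1))^{1/k}\bigr\rfloor .$$
Since $3k+1\le4^k$ and $(k+1)^2\le4^k$, we have
$$m\ge\lfloor n^{1/k}/4\rfloor\ge2^{4k+10}D\ge768\,(k+1)^2\,4^kD .$$
The formula $H_k$ has size at most $(3k+1)m^k\le n$. As $m\ge2k$, we also have $n<(3k+1)(m+1)^k\le8k\,m^k$.

By (5), the value of $H_k$ depends on all $m^k\ge n/(8k)$ marked variables. By Lemma 3.3, an equivalent formula of depth at most $D$ has size at least $2^{k-1}m^k\ge2^kn/(16k)$. ∎

Let $L(n,D)$ be the least $L$ such that every division-free formula of size at most $n$ has an equivalent formula of size at most $L$ and depth at most $D$. Similarly, let $T(n)$ be the least $T$ such that every division-free formula of size at most $n$ has an equivalent formula with size × depth $\le T$. The following bounds hold whether or not the new formula may use division.

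**Corollary 3.4.** *Over every field:*

1. $n\cdot2^{(1/3-o(1))\sqrt{\log n}}\le T(n)\le n\cdot2^{(2+o(1))\sqrt{\log n}}$.
2. *If $\log D=\omega(\sqrt{\log n})$ and $\log D=o(\log n)$, then $L(n,D)=n^{1+(1\pm o(1))/\log D}$.*

*Proof.* Let $n$ be sufficiently large.

For the upper bound on $T(n)$, take $k=\lceil\sqrt{\log n}\rceil$ in Theorem 3.1(1). The product of size and depth is at most $3k\,4^kn$.

For the lower bound, take $k=\lfloor\sqrt{\log n}/3\rfloor\ge3$. Then $n^{1/k}\ge2^{9k}\ge2^k\cdot2^{4k+12}$. Consider a formula equivalent to the one from Theorem 3.1(2). Either its size is at least $2^kn/(16k)$, or its depth exceeds $2^k$ and its size is at least $n/(8k)$. In both cases the product is at least $2^kn/(16k)$.

For the second statement, let
$$k_1=\Bigl\lceil\frac{\log n}{\log D-\log(6\log n)}\Bigr\rceil,\qquad k_2=\Bigl\lfloor\frac{\log n}{\log D+4\sqrt{\log n}+12}\Bigr\rfloor .$$
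Both numbers tend to infinity, are at most $\sqrt{\log n}$, and equal $(1\pm o(1))\log n/\log D$. They satisfy
$$3k_1\lceil n^{1/k_1}\rceil\le D\le n^{1/k_2}/2^{4k_2+12}.$$
Theorem 3.1 therefore gives $2^{k_2}n/(16k_2)\le L(n,D)\le2^{k_1}n$. ∎

## 4 Products of matrices of constant size

Let $\mathrm{IMM}_n$ be the $(1,2)$-entry of the product of $n$ matrices of format $4\times4$ whose entries are distinct variables. It has circuits of size $O(n)$ and formulas of polynomial size. In this section there is no restriction on the depth.

**Theorem 4.1.** *Over every field, a division-free formula for $\mathrm{IMM}_n$ has size $n\cdot2^{\Omega(\sqrt{\log n})}$.*

We work with a projection of $\mathrm{IMM}_n$. Let $N=\lfloor(n-1)/2\rfloor$. Take marked variables $x_1,\dots,x_N$ and $3\times3$ matrices $M_1,\dots,M_{2N}$ of further distinct variables. The suffix products $S_i=M_iM_{i+1}\cdots M_{2N}$ are invertible over $K(X)$. Define
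$$F_N=\sum_{i=1}^Nx_i\,(S_i)_{1,1}.$$
Put $M_0=I$, $x_i=0$ for $i>N$, and $\mathbf e=(1,0,0)$. Then $F_N$ is the $(1,2)$-entry of
$$\prod_{i=1}^{2N+1}\begin{pmatrix}1&x_i\mathbf e\\0&M_{i-1}\end{pmatrix},$$
where the factors are multiplied from left to right. After padding with an identity matrix if necessary, $F_N$ arises from $\mathrm{IMM}_n$ by substituting variables and constants. So it suffices to prove the bound for $F_N$.

**Lemma 4.2.** *Let $k,D\ge1$. Suppose that an integer $m$ satisfies $m^k\le N$ and $m\ge48\cdot9^4(k+1)^2\,9^kD$. Then every formula of depth at most $D$ for $F_N$ has size at least $3^kN/2$.*

*Proof.* We apply Lemma 3.2 with $g=9$, $h=k+1$ and $R=3^k$. Derivations act on matrices entrywise.

*The probes.* For an integer interval $J=[l,r]\subseteq[1,2N-1]$ and a matrix $E\in K^{3\times3}$, define a derivation $\theta_{J,E}$ by
$$\theta_{J,E}(M_r)=S_rES_{r+1}^{-1},\qquad \theta_{J,E}(M_{l-1})=-S_{l-1}ES_l^{-1}\quad(\text{if }l>1).$$
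All other variables are mapped to $0$. Downward induction using $S_i=M_iS_{i+1}$ shows that
$$\theta_{J,E}(S_i)=\begin{cases}S_iE&\text{if }i\in J,\\0&\text{otherwise.}\end{cases}\tag{6}$$

For each scale $1\le\sigma\le k+1$, pick a uniformly random residue class modulo $m^{\sigma-1}$. Cut the positive integers into intervals after every member of this class, and keep the intervals that meet $[1,N]$. They have length at most $m^{\sigma-1}\le N$, so they lie in $[1,2N-1]$.

Each of the nine matrix units $E_{a,b}$ defines a probe of scale $\sigma$. For every kept interval $J$, it has the class $\{x_i:i\in J\cap[1,N]\}$ with derivation $\theta_{J,E_{a,b}}$. The support contains only entries of matrices $M_r$ with $r$ in the random residue class. Hence the probe is thin.

*The rank.* Take a choice normalized at $x_i$, and let $\delta_{\sigma,a,b}$ be the combination for scale $\sigma$ and matrix unit $E_{a,b}$. By (6), we have $\delta_{\sigma,a,b}(S_i)=S_iE_{a,b}$. Therefore
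$$\delta_{1,a_1,b_1}\cdots\delta_{k+1,a_{k+1},b_{k+1}}\Bigl(\frac{\partial F_N}{\partial x_i}\Bigr)=\bigl(S_iE_{a_1,b_1}\cdots E_{a_{k+1},b_{k+1}}\bigr)_{1,1}.$$
Fix $a_1=b_{k+1}=1$. The right-hand side equals $(S_i)_{1,1}\neq0$ if $b_\sigma=a_{\sigma+1}$ for all $1\le\sigma\le k$, and it equals $0$ otherwise.

Each of these $k$ conditions compares one coordinate of the row index with one coordinate of the column index, and each free coordinate appears in exactly one condition. Thus $\mathrm{Mat}(\partial F_N/\partial x_i)$ contains a non-zero multiple of a permutation matrix of order $3^k$. ∎

Each scale gains a factor $3$ in Lemma 4.2, whereas each round of balancing costs only a factor $2$. This difference lets us remove the depth restriction.

*Proof of Theorem 4.1.* Let $N$ be sufficiently large, and suppose that $F_N$ has a division-free formula of size $L$. Put
$$k=\bigl\lfloor\sqrt{(\log N)/20}\bigr\rfloor,\qquad m=2^{20k},\qquad q=2^{16k},\qquad j=\lceil5k/4\rceil+4 .$$
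If $L>2^kN$, we are done. Otherwise
$$\log L\le20(k+1)^2+k\le20k^2+64k\le j\log q.$$
Lemma 2.3 then gives a formula for $F_N$ of size at most $2^jL$ and depth at most $D=3jq$.

We have $m^k\le N$. Moreover, $m/D=16^k/(3j)$ exceeds $48\cdot9^4(k+1)^2\,9^k$ for large $k$. Lemma 4.2 yields $2^jL\ge3^kN/2$. Since $j\le5k/4+5$ and $3/2^{5/4}>5/4$, we obtain
$$L\ge\frac N{64}\Bigl(\frac54\Bigr)^k=n\cdot2^{\Omega(\sqrt{\log n})}.\qquad∎$$

## 5 Open problems

**Logarithmic depth.** At depth $O(\log n)$, the worst-case size lies between $n\cdot2^{\Omega(\sqrt{\log n})}$ and $n^{1+\varepsilon}$. Does depth $c\log n$ force size $n^{1+\varepsilon(c)}$ for some $\varepsilon(c)>0$? Lemma 3.2 needs consecutive scales to differ by a factor larger than $R^2$. With $R=2^k$, this leaves room for only $O(\sqrt{\log n})$ scales.

**Matrix products.** The same restriction limits Theorem 4.1. Does $\mathrm{IMM}_n$ require formulas of size $n^{1+\varepsilon}$ for some fixed $\varepsilon>0$?

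**Input formulas with division.** The lower bounds of Section 3 allow division in the balanced formula, but Lemma 2.3 assumes a division-free input. With division, the affine functions in its proof become fractional linear functions. We have not determined which constant replaces the base $2$ of Theorem 3.1 in that case.

## References

[1] M. Ben-Or and R. Cleve. Computing algebraic formulas using a constant number of registers. *SIAM Journal on Computing*, 21(1):54–58, 1992.

[2] M. L. Bonet and S. R. Buss. Size-depth tradeoffs for Boolean formulae. *Information Processing Letters*, 49(3):151–155, 1994.

[3] R. P. Brent. The parallel evaluation of general arithmetic expressions. *Journal of the ACM*, 21(2):201–206, 1974.

[4] R. P. Brent, D. J. Kuck and K. Maruyama. The parallel evaluation of arithmetic expressions without division. *IEEE Transactions on Computers*, C-22(5):532–534, 1973.

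[5] N. H. Bshouty, R. Cleve and W. Eberly. Size-depth tradeoffs for algebraic formulas. *SIAM Journal on Computing*, 24(4):682–705, 1995.

[6] S. Chillara, N. Limaye and S. Srinivasan. Small-depth multilinear formula lower bounds for iterated matrix multiplication, with applications. In *Proceedings of STACS 2018*, LIPIcs 96, pages 21:1–21:15, 2018.

[7] B. Commentz-Walter. Size-depth tradeoff in monotone Boolean formulae. *Acta Informatica*, 12:227–243, 1979.

[8] B. Commentz-Walter and J. Sattler. Size-depth tradeoff in non-monotone Boolean formulae. *Acta Informatica*, 14:257–269, 1980.

[9] D. Coppersmith and B. Schieber. Lower bounds on the depth of monotone arithmetic computations. *Journal of Complexity*, 15(1):17–29, 1999.

[10] H. Fournier, N. Limaye, G. Malod, S. Srinivasan and S. Tavenas. Towards optimal depth-reductions for algebraic formulas. In *Proceedings of CCC 2023*. arXiv:2302.06984.

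[11] K. Kalorkoti. A lower bound for the formula size of rational functions. *SIAM Journal on Computing*, 14(3):678–687, 1985.

[12] N. Limaye, S. Srinivasan and S. Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. In *Proceedings of FOCS 2021*, pages 804–814.

[13] N. Nisan. Lower bounds for non-commutative computation. In *Proceedings of STOC 1991*, pages 410–418.

[14] N. Nisan and A. Wigderson. Lower bounds on arithmetic circuits via partial derivatives. *Computational Complexity*, 6(3):217–234, 1997.

[15] E. Shamir and M. Snir. On the depth complexity of formulas. *Mathematical Systems Theory*, 13:301–322, 1979.

[16] A. Shpilka and A. Wigderson. Depth-3 arithmetic circuits over fields of characteristic zero. *Computational Complexity*, 10(1):1–27, 2001.
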